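# The vortex as the exact ground state of a thin ferromagnetic disc

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the full three-dimensional micromagnetic energy, with its nonlocal stray field and without boundary conditions, in a circular cylinder of radius $R$ and thickness $t$, measured in exchange lengths. For every small $t$ and every large $R$ with $tR\ge K\log R\log\log R$, we prove that there are exactly four minimisers: an axially symmetric vortex, with either polarity and either sense of circulation. The size condition is optimal up to the universal constant $K$. Below it, minimisers are not axially symmetric and have no interior vortex, although the vortex remains a strict local minimiser down to $tR\ge K$. The proof combines Jacobian estimates, a lower bound for Néel walls and a nonlinear stability estimate that is uniform in $R$.

*AMS classification:* Primary: 82D40, Secondary: 35Q56, 35B06, 49J45

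*Keywords:* micromagnetics, ground state, uniqueness, axial symmetry, Jacobian, interior vortex, boundary vortices, Néel wall

## 1 Introduction

For a thickness $t>0$ and a radius $R>0$, let $\Omega=B_R\times(-\frac t2,\frac t2)\subset\mathbb R^3$. We study the energy

$$E(m)=\frac1t\int_\Omega|\nabla m|^2dx+\frac1t\int_{\mathbb R^3}|\nabla U|^2dx,\qquad \Delta U=\operatorname{div}(m\mathbf 1_\Omega)\ \text{ in }\mathbb R^3,\tag{1.1}$$

of a magnetisation $m\in H^1(\Omega;\mathbb S^2)$. This is the micromagnetic energy per unit thickness of a soft ferromagnet, with the exchange length as the unit of length. Minimisers exist by the direct method.

Experiments show that small discs are magnetised in their plane, while larger discs carry a vortex with an out-of-plane core [4, 28]. Both states are stable in an intermediate range [7]. Three lines of mathematical work bear on this picture.

**Boundary vortices in small discs.** Kohn-Slastikov [20] identified the thin-film limit for $tR\log(R/t)\sim1$, and Kurzke [21] analysed the boundary vortices of the limit model. Ignat-Kurzke [12] introduced the global Jacobian, which detects interior and boundary vortices together. With it they obtained in [13] a second order $\Gamma$-expansion of (1.1) in a regime with $tR\ll1$, where minimisers develop two boundary vortices. The case $tR\sim1$ was treated by Moser [24]. In these regimes an interior vortex is too expensive to occur in a ground state.

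**Néel walls and interior vortices in larger discs.** For $tR\gg1$ the nonlocal term creates Néel walls. Ignat-Knüpfer [11] studied a $360^\circ$ wall along a radius in an $\mathbb S^1$-valued model. Ignat-Otto [17] proved compactness in the presence of an interior vortex, for a two-dimensional model with an imposed tangential boundary condition. They also compare the costs $tR/\log(tR)$ of a wall and $2\pi\log R$ of a vortex, which suggests the threshold below.

**Symmetry of vortices in local models.** For the Ginzburg-Landau energy, radial symmetry of the degree-one vortex is due to Mironescu [23] in the plane and to Pacard-Rivière [26] in large discs. For minimisers in all discs it was proved recently by Chen-Liu-Wei-Yang [3], see also [15]. Ignat-Nguyen [14] proved local minimality of sphere-valued vortices, and Di Fratta-Muratov-Simon-Slastikov [6] proved symmetry of skyrmions. In these works the energy is local and the topology is prescribed.

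We prove uniqueness and exact symmetry for (1.1) itself, where the vortex has to be produced by the stray field. To our knowledge, this had been achieved for the full energy only in the case of the uniform state of small particles, in Brown's theorem [1] and its extensions.

**Notation.** We write $x=(x',x_3)$ and $F=(F',F_3)$, and identify in-plane vectors with complex numbers. On a scalar function of one variable, a prime is a derivative. Cylindrical coordinates are $(r,\theta,x_3)$, and $F_r,F_\theta,F_3$ are the components in the frame $e_r,e_\theta,e_3$. We set $\mathcal R_\beta F=(e^{i\beta}F',F_3)$. The average over the thickness is $\bar F$, and $F^\sharp=F-\bar F$. The mean over the circle $\partial B_r$ is $[\,\cdot\,]_r$.

**All norms on three-dimensional sets are taken with respect to $dx/t$.** In particular this holds for the $L^2$ norm $\|\cdot\|$ and its scalar product $\langle\cdot,\cdot\rangle$. Functions on $B_R$ are regarded as functions on $\Omega$, and are extended by zero when necessary. If $P$ is the orthogonal projection of $L^2(\mathbb R^3;\mathbb R^3)$ onto gradients and $S(F)=\|PF\|^2$, then $E(m)=\|\nabla m\|^2+S(m)$. The constants $c,C>0$ do not depend on $t$ and $R$. We omit the index of sequences.

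### 1.1 The planar vortex and axial symmetry

The core of the vortex is described by the easy-plane energy $\mathcal E(n;G)=\int_G(|\nabla n|^2+n_3^2)\,dx'$ of maps $n:G\subset\mathbb R^2\to\mathbb S^2$. Its Euler-Lagrange equation is

$$-\Delta n+n_3e_3=(|\nabla n|^2+n_3^2)\,n.\tag{1.2}$$

The *planar vortex* is the smooth entire solution $M=fe_\theta+ge_3$, where $f=\sin\Theta(r)$, $g=\cos\Theta(r)$ and

$$\Theta''+\tfrac1r\Theta'=(r^{-2}-1)\sin\Theta\cos\Theta,\qquad\Theta(0)=0,\quad\Theta(\infty)=\tfrac\pi2,\quad 0<\Theta<\tfrac\pi2\ \text{ for }r>0;\tag{1.3}$$

see Hang-Lin [9]. We use the standard facts that $\Theta'>0$ on $[0,\infty)$ and $g+\Theta'+|\Theta''|\le Ce^{-r/2}$. Thus, for a constant $\gamma$ and large $r$ and $R$,

$$\Lambda_M:=|\nabla M|^2+g^2=r^{-2}+O(e^{-r}),\qquad\mathcal E(M;B_R)=2\pi\log R+\gamma+O(e^{-R/2}).\tag{1.4}$$

The energy $E$ is invariant under $m\mapsto\pm Om(O^{-1}\cdot)$ for every orthogonal matrix $O$ preserving $\Omega$. A field $F$ is *axially symmetric* if $F_r,F_\theta,F_3$ do not depend on $\theta$. We call it *symmetric* if, in addition, $F_r$ is odd and $F_\theta,F_3$ are even in $x_3$. The symmetric fields are the fixed points of a subgroup of these invariances.

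### 1.2 Main results

There are universal constants $t_0>0$ and $K\ge100$ for which the following three theorems hold. The first provides the vortex state of the three-dimensional problem.

**Theorem 1.1.** *Let $0<t\le t_0$ and $tR\ge K$.*

i) **Existence of the vortex state.** *The energy $E$ has a symmetric critical point $m^*\in H^2(\Omega;\mathbb S^2)$ with*
$$\|m^*-M\|_{H^2}+\|m^*-M\|_{L^\infty}\le Ct^{1/4}.$$

ii) **Local minimality.** *$m^*$ is a strict local minimiser of $E$ in $H^1(\Omega;\mathbb S^2)$.*

Our main result determines all ground states of large discs.

**Theorem 1.2.** *Let $0<t\le t_0$, $R\ge K$ and*
$$tR\ge K\log R\,\log\log R.\tag{1.5}$$

i) **Uniqueness and symmetry.** *$E$ has exactly four minimisers in $H^1(\Omega;\mathbb S^2)$, namely*
$$\sigma_1m^*_\theta e_\theta+\sigma_2(m^*_re_r+m_3^*e_3),\qquad\sigma_1,\sigma_2\in\{\pm1\}.\tag{1.6}$$

ii) **Vortex line and energy.** *We have $m_\theta^*>0$ in $\Omega$ away from the axis, and $\min E=2\pi\log R+\gamma+O(t^{1/2})$.*

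There is no upper bound on $R$, so the thickness may be fixed while $R\to\infty$. Condition (1.5) cannot be improved, except for the constant.

**Theorem 1.3.** *Let $0<t\le t_0$, $R\ge K$ and $tR\le K^{-1}\log R\log\log R$. Then $\min E\le\log R$ and no minimiser is axially symmetric. Moreover, minimisers have no interior vortex, in the sense that*
$$\Big|\int_{B_R}\zeta\,\det\nabla\bar m'\,dx'\Big|\le R^{5/6}\|\nabla\zeta\|_{L^\infty}\quad\text{for all }\zeta\in W_0^{1,\infty}(B_R).$$

For comparison, the best constant in the last inequality is of order $R$ for a centred vortex.

**Remark 1.1.** The radius at which the interior vortex becomes the ground state is therefore of order $t^{-1}|\log t|\log|\log t|$. In the range $K\le tR\le K^{-1}\log R\log\log R$ the vortex is a local but not a global minimiser. Such metastability is mentioned as a conjecture for the reduced model in [12], see also [2]; that model corresponds to $tR\ll1$, which we do not treat. The constants $t_0$ and $K$ come from compactness arguments and are not explicit. We do not locate the transition between the ranges of Theorems 1.2 and 1.3.

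The main obstacle to exact symmetry is that two deformations of the vortex are very cheap. Displacing it by $a$ costs about $t|a|^2/R$, and turning its core by an angle $\beta$ costs about $\beta^2/|\log t|$. For large $R$, the first cost is far below the error of a two-dimensional approximation of $E$. We therefore compare a minimiser with the exact solution $m^*$, after removing $a$ by a change of variables and $\beta$ by a rotation. The stray field then controls both parameters.

Sections 2 and 3 contain the tools, and Section 4 constructs $m^*$. Section 5 carries out the comparison, and Section 6 shows that it applies to every minimiser. Section 7 proves optimality.

## 2 Estimates for the stray field

From now on $t$ is small and $R$ is large. Poincaré's inequality in $x_3$ and Sobolev's inequalities give, with uniform constants,

$$\|F^\sharp\|\le t\|\partial_3F\|,\qquad\|F\|_{L^4}\le C\|F\|_{H^1},\qquad\|F\|_{L^\infty}\le C\|F\|_{W^{1,4}}\le C\|F\|_{H^2}.\tag{2.1}$$

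For the uniformity, extend $F$ by repeated even reflection to a cylinder of thickness about one.

A field $\varphi(r,x_3)e_\theta$ is divergence free in $\mathbb R^3$, so it is annihilated by $P$. Hence $PF$ has no $e_\theta$-component if $F$ is axially symmetric. For fields independent of $x_3$ we use the classical formula (see [20])

$$S(F)=\int_{\mathbb R^2}k(t|\xi|)\Big|\frac\xi{|\xi|}\cdot\widehat{F'}\Big|^2+\big(1-k(t|\xi|)\big)|\widehat{F_3}|^2\,d\xi,\qquad k(s)=1-\frac{1-e^{-s}}s,\tag{2.2}$$

where $c\min(s,1)\le k(s)\le\min(s,1)$.

We also need an elementary inequality. If $\int_{\mathbb R^2}|G(\cdot+y)-G|^2\le V|y|$ for $|y|\le1$, then

$$\int_{\mathbb R^2}\min(|\xi|,h^{-1})|\hat G|^2d\xi\le\int_{\mathbb R^2}|G|^2+CV|\log h|\qquad\text{for }0<h<1.\tag{2.3}$$

Indeed, averaging the assumption over $|y|=1/s$ gives $\int_{|\xi|>s}|\hat G|^2\le CV/s$ for $s\ge1$, and we integrate in $s$. For a bounded $BV$ function one can take $V=2\|G\|_{L^\infty}|DG|(\mathbb R^2)$. For the extension by zero of $G\in H^1(B_R)$ one can take $V=C\|G\|_{H^1}^2$.

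**Lemma 2.1.** *For $u\in H^1(B_R;\mathbb R^2)$, $\varphi\in H^1(B_R)$ and $\zeta\in H^1(\mathbb R^2)$,*

$$S(u)\le Ct^{1/2}\|u\|_{H^1}^2,\qquad\|P(\varphi e_3)-\varphi e_3\|^2=\|\varphi\|^2-S(\varphi e_3)\le Ct^{1/2}\|\varphi\|^2_{H^1},\tag{2.4}$$

$$\Big|\int_{B_R}u\cdot\nabla\zeta\Big|^2\le C\,S(u)\Big(t^{-1}\|\zeta\|^2_{\dot H^{1/2}(\mathbb R^2)}+\|\nabla\zeta\|^2_{L^2(\mathbb R^2)}\Big).\tag{2.5}$$

*For $F\in H^1(\Omega;\mathbb R^3)$, setting $\mathcal N(F)=S(\bar F')+\|\partial_3F'\|^2+\|F_3\|_{H^1}^2$,*

$$\big|S(F)-S(\bar F')-\|F_3\|^2\big|\le Ct^{1/2}\mathcal N(F).\tag{2.6}$$

**Proof.** Formula (2.2) and (2.3) with $h=t$ give (2.4). Estimate (2.5) is the Cauchy-Schwarz inequality in Fourier space, since $1/k(s)\le C(1+1/s)$. By (2.1),
$$|S(F)-S(\bar F)|\le Ct\big(S(\bar F)+\|\partial_3F\|^2\big).$$
As $S(\bar F)=S(\bar F')+S(\bar F_3e_3)$, (2.6) follows from (2.4). $\square$

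For a magnetisation $m$ **we always write $u=\bar m'$**, so that $|u|\le1$. By (2.6),

$$E(m)=\|\nabla m\|^2+\|m_3\|^2+S(u)+O\big(t^{1/2}\mathcal N(m)\big).\tag{2.7}$$

We have $\int_{B_R}(1-|u|^2)=\|m_3\|^2+\|m'^\sharp\|^2\le\mathcal N(m)$. Therefore $E$ controls a Ginzburg-Landau energy:

$$E(m)\ge\int_{B_R}e(u)+\|\nabla'm'^\sharp\|^2+\tfrac12\mathcal N(m),\qquad e(u):=|\nabla u|^2+\tfrac14(1-|u|^2)^2.\tag{2.8}$$

Since $S(M')=0$, we also have

$$E(M)=\mathcal E(M;B_R)+O(t^{1/2}).\tag{2.9}$$

## 3 Rigidity and stability of the planar vortex

We first need the easy-plane counterpart of Mironescu's theorem [23]. The proof adapts his use of a weighted Pohozaev identity; the constraint is handled by convexity in the variable $\log n_3$.

**Proposition 3.1.** *Let $n:\mathbb R^2\to\mathbb S^2$ be a smooth solution of (1.2) with $n_3\ge0$ and*
$$n_3\in H^1(\mathbb R^2),\qquad\int_{r>1}|\nabla(e^{-i\theta}n')|^2<\infty.\tag{3.1}$$
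*Then $n=\mathcal R_\beta M(\cdot-b)$ for some $\beta\in\mathbb R$ and $b\in\mathbb R^2$.*

**Proof.** A dot denotes $r\partial_r$.

**Step 1.** *Pohozaev's identity.* Let $w=e^{-i\theta}n'$. By (3.1),
$$r^2\big[|\nabla w|^2+|\nabla n_3|^2+n_3^2\big]_r\to0$$
along a sequence $r\to\infty$. On these circles $n'$ has degree one, so $n'$ has a zero. As (3.1) is invariant under translations, we may assume $n(0)=e_3$. Then $n_3>0$ by the strong maximum principle.

Multiplying (1.2) by $\dot n$ and integrating gives

$$\big[|\partial_\theta n|^2-|\dot n|^2+r^2n_3^2\big]_r=2\int_0^r[n_3^2]_s\,s\,ds.\tag{3.2}$$

The left side tends to $1$ along circles chosen as above. The same holds for $M$. Hence $\Pi(r):=\int_0^r([n_3^2]_s-g^2)s\,ds$ tends to $0$ at infinity. Near the origin, $\Pi=O(r^4)$.

**Step 2.** *A convexity inequality.* The function $y=\log n_3\le0$ satisfies
$$\Delta y+|\nabla y|^2+|\nabla n|^2=1-n_3^2.$$
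Testing with the square of a cut-off function gives $\int_{B_r}|\Delta y|\le Cr^2$ for large $r$. So $Y(r)=[y]_r$ and $\dot Y$ grow at most quadratically. Averaging the equation and using (3.2),

$$\ddot Y+\big[\dot y^2+2|\dot n|^2+(\partial_\theta y)^2\big]_r+2\int_0^r[n_3^2]_s\,s\,ds=r^2.\tag{3.3}$$

Where $y<0$, we have
$$\dot y^2+2|\dot n|^2=H(y,\dot y)+2|n'|^2\big|r\partial_r(n'/|n'|)\big|^2,\qquad H(y,\xi)=\frac{\xi^2}{\tanh(-y)}.$$
The function $H$ is convex on $\{y<0\}$, because $\tanh(-y)$ is positive and concave there. Its partial derivatives at $(y_0,\dot y_0)$, where $y_0=\log g$, are
$$H_1=\frac{4\dot\Theta^2}{f^2},\qquad H_2=-\frac{2(1+g^2)\dot\Theta}{fg}.$$
Thus $\dot y^2+2|\dot n|^2$ lies above the tangent plane of $H$ at this point. This remains true where $y=0$, since $\dot y=0$ there and $H(\cdot,0)=0$.

Let $D=Y-y_0$. Subtracting (3.3) for $M$ from (3.3) for $n$, and using also the convexity of $e^{2y}$, we get

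$$\ddot D+H_2\dot D+H_1D+2\Pi=-d_1,\qquad\dot\Pi=r^2(2g^2D+d_2),\qquad d_1,d_2\ge0.\tag{3.4}$$

If $d_2\equiv0$, then $n_3=g$. If also $d_1\equiv0$, then $n'/f$ is independent of $r$.

**Step 3.** *A monotone quantity.* Set
$$p=-r\partial_r(f^{-2})=\frac{2g\dot\Theta}{f^3}>0,\qquad q=\frac{2(1-r^2)g^2}{f^2}+\frac{2\dot\Theta^2}{f^4}.$$
From $\ddot\Theta=(1-r^2)fg$ we compute $\dot p-q=pH_2$ and $-\dot q=pH_1+4r^2g^2/f^2$. With (3.4), this gives
$$r\partial_r\Big(p\dot D-qD-\frac{2\Pi}{f^2}\Big)=-p\,d_1-\frac{2r^2}{f^2}\,d_2.$$

The bracket tends to $0$ at infinity, as $p$ and $q$ decay exponentially. At the origin we have $D=\alpha r^2+O(r^4)$ and $\dot D=2\alpha r^2+O(r^4)$ for some $\alpha$, while $r^2p\to2/\Theta'(0)^2$ and $r^2q\to4/\Theta'(0)^2$. So the bracket tends to $0$ there as well.

Hence $d_1=d_2=0$ and $n'=fe^{i\varphi(\theta)}$. Equation (1.2) implies $\operatorname{div}(n'\times\nabla n')=0$, so $\varphi''=0$. As the degree is one, $n=\mathcal R_\beta M$. $\square$

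For $V\in H^1(\Omega;\mathbb R^3)$ we define
$$Q(V)=\|\nabla V\|^2+\|V_3\|^2-\langle\Lambda_M,|V|^2\rangle,$$
$$\|V\|_X^2=\|V\|^2_{H^1(r<1)}+\|V_3\|^2_{H^1(r>1)}+\|\nabla(e^{-i\theta}V')\|^2_{L^2(r>1)}.$$
Clearly $\|V\|_X\le C\|V\|_{H^1}$. By (2.1) and by integration along rays,

$$\|V^\sharp\|_{H^1}\le C\|V\|_X,\qquad[|\bar V|^2]_r\le C(1+\log r)\|V\|_X^2\quad\text{for }r\ge1.\tag{3.5}$$

Step 1 of the next proof is the familiar nondegeneracy argument of [22, 14].

**Proposition 3.2.** *Consider a sequence with $t\to0$, $R\to\infty$ and $\|V\|_X=1$. Assume that:*

(a) *$\bar V\cdot M\to0$ in $L^1_{loc}(\mathbb R^2)$;*

(b) *$\bar V$ is orthogonal in $L^2(B_1)$ to $Z_1=\partial_1M$, $Z_2=\partial_2M$ and $Z_3=e_3\times M$;*

(c) *for a fixed $r_0$ and functions $\varrho$ bounded in $L^2(B_R)$, the map $w=e^{-i\theta}\bar V'$ satisfies*
$$\big[|\partial_\theta w|^2+2w\times\partial_\theta w\big]_r\ge\big[\tfrac14|\partial_\theta w|^2-\varrho^2\big]_r\quad\text{for a.e. }r\in(r_0,R).$$

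*Then $\liminf Q(V)>0$.*

**Proof.** **Step 1.** *If $W:\mathbb R^2\to\mathbb R^3$ satisfies $W\cdot M=0$ and $\|W\|_X<\infty$, then $Q(W)\ge0$, with equality only on the span of the $Z_j$.*

Write $W=\varphi\,(ge_\theta-fe_3)-\psi e_r$. The integrand of $Q$ is
$$|\nabla\varphi|^2+|\nabla\psi|^2+\frac{2g}{r^2}(\varphi\partial_\theta\psi-\psi\partial_\theta\varphi)+a_1\varphi^2+a_2\psi^2,$$
with $a_1=(g^2-f^2)(r^{-2}-1)$ and $a_2=g^2(r^{-2}-1)-\Theta'^2$. The norm $\|W\|_X$ is equivalent to
$$\|W\|_{H^1(B_2)}+\|\varphi\|_{H^1(r>1)}+\|\nabla\psi\|_{L^2(r>1)}.$$
Since $g$ and $a_2$ decay exponentially, $Q$ is continuous on these tangent fields. Those with compact support in $\mathbb R^2\setminus\{0\}$ are dense, by truncation and logarithmic cut-off. By Fatou's lemma, it suffices to derive the following lower bounds for them.

The form splits over the radial pairs $(\varphi,\psi)$ and the pairs $(\varphi_k\cos k\theta,-\psi_k\sin k\theta)$ and $(\varphi_k\sin k\theta,\psi_k\cos k\theta)$, $k\ge1$. By (1.3),
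$$(-\Delta+a_1)(fg)=4\Theta'^2fg,\qquad(-\Delta+a_2)f=0.$$
So the radial part is at least $\int4\Theta'^2\varphi^2+f^2|\nabla(\psi/f)|^2$.

Each of the other pairs contributes $\pi Q_k(\varphi_k,\psi_k)$, where
$$Q_k(\varphi,\psi)=\int_0^\infty\Big(\varphi'^2+\psi'^2+\frac{k^2(\varphi^2+\psi^2)-4kg\varphi\psi}{r^2}+a_1\varphi^2+a_2\psi^2\Big)r\,dr.$$
The positive pair $(\Theta',f/r)$ corresponds to $Z_1$ and $Z_2$, and solves the Euler-Lagrange system of $Q_1$. Writing $\varphi=\Theta'\tilde\varphi$ and $\psi=f\tilde\psi/r$, we obtain
$$Q_1=\int_0^\infty\Big(\Theta'^2\tilde\varphi'^2+\frac{f^2}{r^2}\tilde\psi'^2+\frac{2fg\Theta'}{r^3}(\tilde\varphi-\tilde\psi)^2\Big)r\,dr.$$
Finally, $Q_k(\varphi,\psi)\ge Q_1(|\varphi|,|\psi|)+(k-1)^2\int(\varphi^2+\psi^2)\,dr/r$. This proves the claim.

**Step 2.** *Conclusion.* Both $Q$ and $\|\cdot\|_X^2$ split into the contributions of $\bar V$ and $V^\sharp$, and $Q(V^\sharp)\ge c\|V^\sharp\|_X^2$ by (2.1). For a subsequence, $\bar V\rightharpoonup W$ in $H^1_{loc}$, where $W$ is as in Step 1 and satisfies (b). We have
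$$|\nabla\bar V'|^2=|\nabla w|^2+r^{-2}\big(2w\times\partial_\theta w+|w|^2\big).$$
By (c), (1.4) and (3.5), the contributions of $\{r>\rho\}$ therefore satisfy, for large $\rho$,
$$Q(\bar V;r>\rho)\ge\tfrac14\|\bar V\|^2_{X(r>\rho)}-C\rho^{-2}.$$

If $W\ne0$, lower semicontinuity on $B_\rho$ and $\rho\to\infty$ give $\liminf Q(V)\ge Q(W)>0$. If $W=0$, then $Q(\bar V;r<\rho)=\|\bar V\|^2_{X(r<\rho)}+o(1)$, and $\liminf Q(V)\ge c$. $\square$

## 4 Construction of the vortex state

For $m\in H^2(\Omega;\mathbb S^2)$ let
$$\Lambda[m]=|\nabla m|^2+m\cdot Pm,\qquad T(m)=-\Delta m+Pm-\Lambda[m]m.$$
Then $T(m)\cdot m=0$. If $T(m)=0$ and $\partial_\nu m=0$ on $\partial\Omega$, then $m$ is critical. We fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,\frac14]$ and $\chi=0$ on $[\frac12,\infty)$, and set $\chi_R=\chi(r/R)$.

**Proposition 4.1.** *For small $t$ and $R\ge1/t$ there is a critical point $m^*$ as in Theorem 1.1 i), with $T(m^*)=0$ and $\partial_\nu m^*=0$. Its multiplier $\Lambda^*=\Lambda[m^*]$ and its stray field $\nabla U^*=Pm^*$ satisfy*

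$$\|\Lambda^*-\Lambda_M\|_{L^1}+\|\Lambda^*-\Lambda_M\|_{L^2}\le Ct^{1/4},\tag{4.1}$$

$$\|\nabla U^*\|\le C,\qquad|\langle F',\nabla'U^*\rangle|\le Ct\|\partial_3F'\|\quad\text{for }F'\in H^1(\Omega;\mathbb R^2).\tag{4.2}$$

**Proof.** **Step 1.** *Setting.* Define $\tilde M$ like $M$, with the angle $\frac\pi2-\chi_R(\frac\pi2-\Theta)$. Then $\partial_\nu\tilde M=0$ and $\|\tilde M-M\|_{H^2}\le Ce^{-cR}\le Ct$. By (2.4) and (1.2),
$$\|P\tilde M-ge_3\|+\|T(\tilde M)\|+\|\Lambda[\tilde M]-\Lambda_M\|\le Ct^{1/4}.$$

Let $\Pi_{\tilde M}$ be the pointwise projection onto $\tilde M^\perp$. Let $\mathcal Y$ be the space of symmetric $L^2$ fields that are pointwise orthogonal to $\tilde M$, and let $\mathcal X=\{V\in\mathcal Y\cap H^2:\partial_\nu V=0\}$. For small $V\in\mathcal X$ put
$$m_V=\sqrt{1-|V|^2}\,\tilde M+V,\qquad\mathcal F(V)=\Pi_{\tilde M}T(m_V)\in\mathcal Y.$$
If $\mathcal F(V)=0$, then $T(m_V)$ is parallel to $\tilde M$ and orthogonal to $m_V$, so it vanishes.

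The field $\tilde M$ is bounded in $W^{2,\infty}$, and $P\tilde M$ is bounded in $L^2$. By (2.1), $\mathcal F$ therefore has uniformly bounded second derivatives on a fixed ball of $\mathcal X$. Moreover,
$$\|\mathcal F(0)\|+\|D\mathcal F(0)-L\|_{\mathcal X\to\mathcal Y}\le Ct^{1/4},\qquad L=\Pi_{\tilde M}(-\Delta+P-\Lambda_M).$$

**Step 2.** *$L$ is uniformly invertible.* Let $V\in\mathcal Y\cap H^1$. Since $V_r$ is odd, $\bar V$ is a radial multiple of $\tilde M_3e_\theta-\tilde M_\theta e_3$. Hence (a), (b) and (c) of Proposition 3.2 hold trivially. Also $|\bar V|\le C|\bar V_3|$ for $r>1$, so $\|V\|_{H^1}\le C\|V\|_X$. By that proposition and (2.6), for small $t$,
$$\|\nabla V\|^2+S(V)-\langle\Lambda_M,|V|^2\rangle\ge c\|V\|_{H^1}^2.$$

Given $G\in\mathcal Y$, the Lax-Milgram lemma yields a weak solution of $LV=G$ with $\|V\|_{H^1}\le C\|G\|$. By symmetry, the equation holds against all tangent test fields. For normal test fields, $V\cdot\tilde M=0$ and $\partial_\nu\tilde M=0$ give
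$$\langle\nabla V,\nabla(\zeta\tilde M)\rangle=\langle2\nabla V\cdot\nabla\tilde M+V\cdot\Delta\tilde M,\zeta\rangle.$$
Thus $V$ solves a homogeneous Neumann problem with $\|\Delta V\|\le C\|G\|$. In a convex domain such a solution belongs to $H^2$ and satisfies $\|D^2V\|\le\|\Delta V\|$, see [8, Chapter 3].

The contraction principle now gives a zero of $\mathcal F$ with $\|V\|_{H^2}\le Ct^{1/4}$. We set $m^*=m_V$.

**Step 3.** *Proof of (4.1) and (4.2).* Let $v=m^*-M$. By (2.4), $\|\nabla U^*-ge_3\|\le Ct^{1/4}$. The field $\nabla U^*$ is symmetric and has no $e_\theta$-component. So $\nabla'U^*$ is odd in $x_3$, which gives (4.2).

For the same reason, $m^*\cdot\nabla U^*=(ge_3+v)\cdot\nabla U^*$. This differs from $g^2$ by $O(t^{1/4})$ in $L^1\cap L^2$. Axial symmetry gives $|\partial_\theta v|\le|v|$, and hence
$$\big||\nabla m^*|^2-|\nabla M|^2\big|\le|\nabla v|^2+C(1+r)^{-2}(|v|+|\nabla v|).$$
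With (2.1), this proves (4.1). $\square$

## 5 Uniqueness near a vortex. Proof of Theorem 1.1

The following result is the central step. The displacement $a$ need not be bounded, and the angle $\beta$ need not be small.

**Proposition 5.1.** *Consider a sequence with $t\to0$, $tR\to\infty$ and $m\in H^1(\Omega;\mathbb S^2)$ with $E(m)\le E(m^*)$. Assume that there are $a\in\mathbb R^2$ with $|a|=o(R)$ and $\beta\in\mathbb R$ such that*

$$\|\mathcal R_{-\beta}m(\cdot+a)-M\|_{X(\Omega-a)}\to0,\qquad S(u)\to0,\qquad u(R\,\cdot)\to e_\theta\ \text{ in }L^2(B_1).\tag{5.1}$$

*Then $m=m^*$ for all but finitely many members of the sequence.*

**Proof.** **Step 1.** *Choice of $a$ and $\beta$.* Consider the continuous maps
$$(b,\alpha)\mapsto\Big(\int_{B_1}\big(\mathcal R_{-\beta-\alpha}\bar m(\cdot+a+b)-\bar m^*\big)\cdot Z_j\Big)_{j=1,2,3}.$$
Near $0$ they converge uniformly to the same expression with $\mathcal R_{-\alpha}M(\cdot+b)-M$ in the bracket. The limit has a nondegenerate zero at $0$, as the $Z_j$ are linearly independent. By degree theory, the maps have zeros that tend to $0$. We change $(a,\beta)$ accordingly, which preserves (5.1), and normalise $|\beta|\le\pi$.

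Let $\varepsilon=|a|/R$ and $\Phi(x)=x+\chi_R(x)a$. This is a diffeomorphism of $\Omega$ and of $\mathbb R^3$. Put
$$v=m\circ\Phi-m^*,\qquad z=\mathcal R_{-\beta}m\circ\Phi-m^*,\qquad\delta^2=\|z\|_X^2+S(u).$$
Then $z$ satisfies (b) of Proposition 3.2, and

$$v=\mathcal R_\beta z+(e^{i\beta}-1)m^{*\prime},\qquad v_3=z_3.\tag{5.2}$$

The map $\Phi$ is a translation for $r<R/4$. For $r>R/4$, the polar angles of $\Phi(x)-a$ and $x$ differ by a function with gradient $O(\varepsilon/R)$. So (5.1) and Proposition 4.1 imply $\delta\to0$.

For changes of variables we use
$$J=\det D\Phi=1+a\cdot\nabla\chi_R,\qquad\mathsf B=J\,D\Phi^{-1}=J\,I-a\otimes\nabla\chi_R,\qquad\mathsf A=\mathsf B\,D\Phi^{-T}.$$
The matrices $\mathsf A-I$ and $\mathsf B-I$ are $O(\varepsilon)$, independent of $x_3$, and supported in $\Sigma=\{R/4\le r\le R/2\}$. The second is linear in $a$, and the first is linear in $a$ up to $O(\varepsilon^2)$.

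**Step 2.** *We have $Q(z)\ge c\|z\|_X^2$.* We may assume $z\ne0$, and apply Proposition 3.2 to $z/\|z\|_X$. Condition (a) follows from $2m^*\cdot z=-|z|^2$.

To check (c), let
$$W=e^{-i\theta}\,\overline{(m^*+z)}{}'=i\bar m^*_\theta+e^{-i\theta}\bar z',\qquad\varrho=|W|^2-(\bar m_\theta^*)^2.$$
Both $m^*$ and $m^*+z$ have unit length, so $|\varrho|\le2|\bar z_3|+4\overline{|z^\sharp|}$. Thus $\|\varrho\|\le C\|z\|_X$.

On the circle $\partial B_r$, let $W_k$ be the Fourier coefficients of $W$, and put $\sigma^2=\sum_{k\ne0}|W_k|^2$. Trace inequalities give $\sigma+[|\varrho|]_r\le C\|z\|_X\to0$, uniformly for $r\ge2$. Hence $|W_0|\ge\frac12$ for $r$ above a fixed $r_0$.

Comparing the $k$-th coefficients in $|W|^2=(\bar m^*_\theta)^2+\varrho$ gives
$$|W_0|\,\big||W_k|-|W_{-k}|\big|\le[|\varrho|]_r+\sigma^2.$$
So $|W_{-k}|^2\le2|W_k|^2+C([\varrho^2]_r+\sigma^4)$. We use this for $k=1,2$, and $k^2+2k\ge k^2/3$ for $|k|\ge3$, to obtain
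$$\sum_k(k^2+2k)|W_k|^2\ge\frac13\sum_kk^2|W_k|^2-C[\varrho^2]_r-C\sigma^4.$$
As $\sigma\to0$, this yields (c).

**Step 3.** *The stray field controls the phase:*

$$\beta^2+\sup_{1\le r\le R}[|\bar z|^2]_r\le C|\log t|\,\delta^2,\tag{5.3}$$

$$\|\partial_3v\|+\|\nabla v\|_{L^2(\Sigma)}\le C\delta,\qquad\|v\|_{L^2(\rho<r<2\rho)}\le C\rho\delta\quad\text{for }\rho\ge1/t.\tag{5.4}$$

Let $\mathbf v=(v_r,v_\theta,v_3)$ and $\delta_1=\delta+t^{1/4}|\beta|\to0$. By (5.2) and Proposition 4.1,
$$\|\partial_3v\|+\|\nabla\mathbf v\|_{L^2(r>1/t)}\le C\delta_1.$$
For $1/t\le\rho\le R/8$, let $\mu(\rho)$ be the mean of $\mathbf v$ over $\Omega\cap\{\rho<r<2\rho\}$. By Poincaré's inequality, the mean of $|\mathbf v-\mu|^2$ there is at most $C\delta_1^2$. Clearly $|\mu_3|\le C\delta$.

Apply (2.5) to the compactly supported function $\zeta$ that is radial about $a$, has slope $1/\rho$ between the radii $\rho$ and $2\rho$, and has slope zero elsewhere. Since $\bar m^*_r=0$, we get
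$$\rho^2\mu_r^2\le C\delta^2(\rho/t+1),\qquad\text{so}\qquad|\mu_r|\le C\delta.$$

Averaging the identity $v\cdot(2m^*+v)=0$ now gives
$$\big|\mu_\theta\,(2+o(1)+\mu_\theta)\big|\le C\delta_1,$$
uniformly in $\rho$. By the last condition in (5.1), $\mu_\theta(R/8)\to0$. As $\mu_\theta$ is continuous, it follows that $|\mu_\theta|\le C\delta_1$ for all these $\rho$. This proves (5.4) with $\delta_1$ in place of $\delta$; the region $r>R/8$ is covered by one more use of Poincaré's inequality.

Integration along rays then gives $[|\bar v|^2]_r\le C\delta_1^2$ for $1/t\le r\le R$. At $r=1/t$, (5.2) and (3.5) yield
$$\beta^2\le C\delta_1^2+C|\log t|\delta^2.$$
The term $Ct^{1/2}\beta^2$ on the right can be absorbed. So $\beta^2\le C|\log t|\delta^2$ and $\delta_1\le C\delta$. The bound on $\bar z$ follows from (3.5) for $r\le1/t$, and from (5.2) for $r\ge1/t$.

**Step 4.** *The stray field controls the position: $\varepsilon\le o(1)\,\delta$.* Assume $a\ne0$. Take $\zeta_0=\eta(r)\sin(\theta-\arg a)$, where $\eta=1$ on $[2/t,R]$, $\eta=0$ outside $[1/t,2R]$ and $|\eta'|\le C/r$. The function $\zeta=\zeta_0\circ\Phi^{-1}$ satisfies
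$$\|\zeta\|^2_{\dot H^{1/2}}\le C\|\nabla\zeta\|^2_{L^{4/3}}\le CR,\qquad\|\nabla\zeta\|_{L^2}^2\le C\log R.$$
By (2.5) and a change of variables,
$$\Big|\int_{B_R}\mathsf B(\bar m_\theta^*e_\theta+\bar v')\cdot\nabla\zeta_0\Big|=\Big|\int_{B_R}u\cdot\nabla\zeta\Big|\le C\delta\sqrt{R/t}=o(R)\,\delta.$$

Since $\mathsf Be_\theta=Je_\theta$, the contribution of $\bar m^*_\theta e_\theta$ equals
$$\pi|a|\int_0^R\bar m^*_\theta\,\partial_r\chi_R\,dr=-(\pi+o(1))|a|.$$

We bound the other contributions by (5.4). That of $(\mathsf B-I)\bar v'$ is $O(\varepsilon R\delta)$, and that of $\bar v_re_r$ is $O(\delta/t)$. For $r>1/t$, the identity $2m^*\cdot v=-|v|^2$ gives $|v_\theta|\le|v|^2+o(1)|v|$. Summing over dyadic annuli,
$$\int_{1/t<r<R}\frac{|\bar v_\theta|}r\,dx'\le CR\big(\delta^2+o(1)\delta\big).$$
All three contributions are $o(R)\delta$, which proves the claim.

**Step 5.** *Expansion of the energy.* A linear function of $a$ that is invariant under rotations of $a$ vanishes. By the axial symmetry of $m^*$, and since $\|\nabla m^*\|_{L^2(\Sigma)}+\|\nabla U^*\|\le C$, this gives
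$$\langle(\mathsf B-I)m^*,\nabla U^*\rangle=0,\qquad|\langle(\mathsf A-I)\nabla m^*,\nabla m^*\rangle|+|\langle(\mathsf A-I)\nabla U^*,\nabla U^*\rangle|\le C\varepsilon^2.$$
With (5.4), we obtain for the exchange energy

$$\|\nabla m\|^2=\langle\mathsf A\nabla(m^*+v),\nabla(m^*+v)\rangle=\|\nabla(m^*+v)\|^2+O(\varepsilon^2+\varepsilon\delta).\tag{5.5}$$

For the stray field, let $\tilde U=U^*\circ\Phi^{-1}$. By (4.2),
$$|\langle(\mathsf B-I)v,\nabla U^*\rangle|\le C\varepsilon\big(t\|\partial_3v\|+\|v_3\|\big)\le C\varepsilon\delta.$$
Therefore

$$\begin{aligned}S(m)-\|Pm-\nabla\tilde U\|^2&=2\langle\mathsf B(m^*+v),\nabla U^*\rangle-\langle\mathsf A\nabla U^*,\nabla U^*\rangle\\&=S(m^*)+2\langle v,\nabla U^*\rangle+O(\varepsilon^2+\varepsilon\delta).\end{aligned}\tag{5.6}$$

To evaluate the square, set $m^\circ=m^*-\bar m_\theta^*e_\theta$. Then $\|m^\circ\|\le C$ and $Pm^\circ=\nabla U^*$. For every $\zeta\in C_c^\infty(\mathbb R^3)$,
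$$\langle m^\circ\circ\Phi^{-1}-\nabla\tilde U,\nabla\zeta\rangle=\big\langle(\mathsf B-I)m^\circ-(\mathsf A-I)\nabla U^*,\nabla(\zeta\circ\Phi)\big\rangle.$$
So $\|P(m^\circ\circ\Phi^{-1})-\nabla\tilde U\|\le C\varepsilon$.

The field $F=m-m^\circ\circ\Phi^{-1}$ satisfies $\bar F'=u$, $F_3=z_3\circ\Phi^{-1}$ and $\partial_3F=(\partial_3v)\circ\Phi^{-1}$. Hence $\mathcal N(F)\le C\delta^2$. By (2.6) and Step 4,

$$\|Pm-\nabla\tilde U\|^2=S(u)+\|z_3\|^2+o(1)\delta^2.\tag{5.7}$$

Let $Q^*(V)=\|\nabla V\|^2-\langle\Lambda^*,|V|^2\rangle$. Testing the equation for $m^*$ with $v$ gives
$$2\langle\nabla m^*,\nabla v\rangle+2\langle\nabla U^*,v\rangle=-\langle\Lambda^*,|v|^2\rangle.$$
Adding (5.5), (5.6) and (5.7), we find

$$E(m)-E(m^*)=Q^*(v)+\|z_3\|^2+S(u)+o(1)\delta^2.\tag{5.8}$$

**Step 6.** *Conclusion.* By (5.2), $Q^*(v)=Q^*(z+\omega m^{*\prime})$ with $\omega=1-e^{-i\beta}$. For the associated bilinear form, the equation for $m^*$ and (4.2) give
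$$|Q^*(\omega m^{*\prime},V)|=|\langle\omega\nabla'U^*,V'\rangle|\le Ct|\beta|\,\|\partial_3V'\|.$$
By (5.3), it follows that $|Q^*(v)-Q^*(z)|\le Ct(|\beta|\delta+\beta^2)=o(1)\delta^2$.

The function $\Lambda^*-\Lambda_M$ is independent of $\theta$. So (4.1), (2.1), (3.5) and (5.3) give
$$|\langle\Lambda^*-\Lambda_M,|z|^2\rangle|\le Ct^{1/4}\Big(\|z\|^2_{L^4(r<1)}+\|z^\sharp\|_{L^4}^2+\sup_{1\le r\le R}[|\bar z|^2]_r\Big)\le Ct^{1/4}|\log t|\,\delta^2.$$
Now (5.8) and Step 2 yield
$$0\ge E(m)-E(m^*)=Q(z)+S(u)+o(1)\delta^2\ge c\,\delta^2.$$
Thus $\delta=0$. Then $z=0$, and $\beta=0$ and $a=0$ by Steps 3 and 4. Hence $m=m^*$. $\square$

**Proof of Theorem 1.1.** Point i) is Proposition 4.1. Suppose that ii) fails for every choice of $t_0$ and $K$. Then there is a sequence with $t\to0$, $tR\to\infty$, $m\ne m^*$, $E(m)\le E(m^*)$ and $\|m-m^*\|_{H^1}\to0$. Since $S(u)\le\|m-m^*\|^2$, (5.1) holds with $a=0$ and $\beta=0$. This contradicts Proposition 5.1. $\square$

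## 6 Nucleation of an interior vortex. Proof of Theorem 1.2

Let $j=u\times\nabla u$. As in [12], we write $\langle\mathcal J(u),\zeta\rangle=-\int j\cdot\nabla^\perp\zeta$. If $\zeta$ vanishes on the boundary, this equals $2\int\zeta\det\nabla u$. For a disc $D$ let
$$\|\mathcal T\|_D=\sup\{\langle\mathcal T,\zeta\rangle:\zeta\in W_0^{1,\infty}(D),\ |\nabla\zeta|\le1\}.$$
We use the vortex ball construction and the Jacobian estimate in the following form.

**Proposition 6.1** ([27, Theorems 4.1 and 6.1]). *Let $D$ be a disc of sufficiently large radius $\rho$, and let $\int_De(u)\le3\pi\log\rho$. Then there are $d\in\{0,\pm1\}$ and $b\in\overline D$ such that*
$$\|\mathcal J(u)-2\pi d\delta_b\|_D\le\rho^{5/6}.$$
*If $d\ne0$, then $\int_De(u)\ge\pi\log\rho$.*

To obtain this form, take vortex balls of total radius $\rho^{4/5}$. The error is then $O(\rho^{4/5}\log\rho)$. Each unit of degree costs at least $\frac{8\pi}5\log\rho-C$, so there is at most one.

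In the next three lemmas we consider a sequence of minimisers $m$ with

$$t\to0,\qquad R\to\infty,\qquad\frac{tR}{\log R\,\log\log R}\to\infty,\tag{6.1}$$

and pass to subsequences freely. By (2.8) and (2.9),

$$\int_{B_R}e(u)+\|\nabla'm'^\sharp\|^2+\tfrac12\mathcal N(m)\le2\pi\log R+C.\tag{6.2}$$

Let $d$ and $b$ be given by Proposition 6.1 in $B_R$. We may assume that $d$ is constant and $b/R\to b_\infty\in\overline{B_1}$.

The first lemma excludes Néel walls. Its Step 2 uses the flow line argument of DeSimone-Knüpfer-Otto [5] and Ignat-Otto [16]. Approximation by $\mathbb S^1$-valued maps is used in [17, 12], with a different construction. For a related rigidity result, see [18].

**Lemma 6.2.** *We have $d\ne0$, $b_\infty=0$ and $u(R\,\cdot)\to\pm e_\theta$ in $L^2(B_1)$.*

**Proof.** In this proof, $u$ denotes the map rescaled to $B_1$. Thus
$$\int_{B_1}|\nabla u|^2+R^2(1-|u|^2)^2\le C\log R.$$
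By (2.5), (6.1) and (6.2),

$$\Big|\int_{B_1}u\cdot\nabla\zeta\Big|^2\le\frac{o(1)}{\log\log R}\Big(\|\zeta\|^2_{\dot H^{1/2}}+R^{-1}\|\nabla\zeta\|_{L^2}^2\Big).\tag{6.3}$$

So the weak limit of $u\mathbf 1_{B_1}$ is divergence free in $\mathbb R^2$. It equals $\nabla^\perp\Psi$ for a $1$-Lipschitz function $\Psi$ that vanishes outside $B_1$.

Let $Z=\{b_\infty\}$ if $d\ne0$, and $Z=\emptyset$ otherwise. Fix $x_0\in B_1\setminus Z$ and discs $D\Subset D'\Subset B_1\setminus Z$ centred at $x_0$.

**Step 1.** *There are smooth maps $w:\overline D\to\mathbb S^1$ with*
$$\|w-u\|_{L^1(D)}\le R^{-1/7},\qquad\int_D|\nabla w|^2\le C\log R.$$

After rescaling, $\|\mathcal J(u)\|_{D'}\le R^{-1/6}$. The bounded fields on $D'$ that annihilate all gradients are the fields $\nabla^\perp\zeta$ with $\zeta\in W_0^{1,\infty}(D')$. By duality, there is a smooth $\psi$ with $\|j-\nabla\psi\|_{L^1(D')}\le2R^{-1/6}$.

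The map $\tilde u=\frac12(3-|u|^2)u$ satisfies $|\nabla\tilde u-i\tilde uj|\le C(1-|u|^2)|\nabla u|$. Hence $\|\nabla(\tilde ue^{-i\psi})\|_{L^1(D')}\le CR^{-1/6}$. After adding a constant to $\psi$, Poincaré's inequality gives $\|u-e^{i\psi}\|_{L^1(D')}\le CR^{-1/6}$.

Let $\psi_\ell$ be the mollification of $\psi$ at scale $\ell=R^{-1/6}$. Then
$$\|\nabla\psi_\ell\|_{L^2(D)}\le\|j\|_{L^2}+C,\qquad\|\psi-\psi_\ell\|_{L^1(D)}\le C\ell\sqrt{\log R}.$$
We take $w=e^{i\psi_\ell}$.

**Step 2.** *There is no $\kappa<1$ such that $\Psi(x)-\Psi(x_0)\le\kappa|x-x_0|$ for all $x\in D$. The same holds for $-\Psi$.*

The field $-w^\perp$ has no zero in $\overline D$. By the Poincaré-Bendixson theorem, its orbit through $x_0$ reaches $\partial D$ in both time directions. This gives a simple arc $\Gamma$, parametrised by arclength $s$, which divides $D$ into two parts. Let $G$ be the part whose outer normal along $\Gamma$ is $w$.

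Fix $\eta\in C_c^\infty(D;[0,1])$ with $\eta=1$ on a disc $B_\rho(x_0)$, and set $\varphi=\eta\mathbf 1_G$. The divergence theorem gives

$$\int_\Gamma\eta\,ds=\int_Gw\cdot\nabla\eta+\int\varphi\operatorname{div}w,\qquad\int_\Gamma\eta\,\partial_s\Psi\,ds=\int_G\nabla^\perp\Psi\cdot\nabla\eta.\tag{6.4}$$

Let $V=|D\varphi|(\mathbb R^2)\le C+\int_\Gamma\eta\,ds$, and let $\varphi_h$ be the mollification of $\varphi$ at scale $h=(\log R)^{-2}$. Using (2.3) for the last bound,
$$\|\varphi-\varphi_h\|_{L^2}^2\le ChV,\qquad|\nabla\varphi_h|\le C/h,\qquad\|\varphi_h\|^2_{\dot H^{1/2}}\le C(1+V)\log\log R.$$
By Step 1 and (6.3),
$$\int\varphi\operatorname{div}w=\int(\varphi-\varphi_h)\operatorname{div}w+\int(u-w)\cdot\nabla\varphi_h-\int u\cdot\nabla\varphi_h=o(1)\sqrt{1+V}.$$

The first identity in (6.4) now shows that $V$ is bounded. So $\mathbf 1_G$ is locally bounded in $BV(\{\eta>0\})$, and $\mathbf 1_G\nabla\eta$ is precompact in $L^1$. Since $w\rightharpoonup\nabla^\perp\Psi$ weakly$^*$, subtracting the two identities gives
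$$\int_\Gamma\eta\,(1-\partial_s\Psi)\,ds\to0.$$
The integrand is nonnegative. If $\kappa$ existed, the part of $\Gamma$ from $x_0$ to its first exit from $B_\rho(x_0)$ would contribute at least $(1-\kappa)\rho$, a contradiction. For $-\Psi$, replace $u$ by $-u$.

**Step 3.** *Identification of $\Psi$.* Let $y\in B_1$, and choose $\sigma=\pm1$ with $\sigma\Psi(y)\ge0$. For $0<\kappa<1$, the function $\sigma\Psi-\kappa|\cdot-y|$ is nonnegative at $y$ and negative on $\partial B_1$. Its maximum over $\overline{B_1}$ is thus attained in $B_1$, and by Step 2 it is attained in $Z$. Hence $d\ne0$, and letting $\kappa\to1$,
$$|\Psi(b_\infty)|\ge|b_\infty-y|\quad\text{for all }y\in B_1.$$
So $1+|b_\infty|\le|\Psi(b_\infty)|\le1-|b_\infty|$. This forces $b_\infty=0$ and $\Psi=\pm(r-1)$ in $B_1$. The weak limit of $u$ is $\pm e_\theta$, and the convergence is strong because $|u|\le1$. $\square$

Next we locate the vortex up to a bounded distance; compare Jerrard-Spirn [19]. Let $\theta_a$ be the polar angle about $a$.

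**Lemma 6.3.** *There are points $a=o(R)$ such that, for every sufficiently large fixed $\rho$,*

$$\int_{B_R\setminus B_\rho(a)}|\nabla u|^2\ge2\pi\log\frac R\rho+\frac12\int_{B_R\setminus B_\rho(a)}|\nabla(e^{-i\theta_a}u)|^2-C\rho^{-1/19}-o(1).\tag{6.5}$$

*This remains true, with another $C$, if $a$ is shifted by a fixed vector.*

**Proof.** **Step 1.** *A lower bound on annuli.* Let $B_{\rho_2}(y)\subset B_R$ and
$$\omega_y(s)=\Big|\int_{\partial B_s(y)}j\cdot\tau\,d\mathcal H^1-2\pi d\Big|,$$
where $\tau$ is the positively oriented unit tangent. Radial test functions show that
$$\int_0^{\rho_2}\omega_y\,ds\le\|\mathcal J(u)-2\pi d\delta_y\|_{B_{\rho_2}(y)}.$$
On $A=B_{\rho_2}(y)\setminus B_{\rho_1}(y)$, we expand $|\nabla(e^{-id\theta_y}u)|^2$ and use $|u|\le1$ to get

$$\int_A|\nabla u|^2\ge2\pi\log\frac{\rho_2}{\rho_1}+\int_A|\nabla(e^{-id\theta_y}u)|^2-2\int_{\rho_1}^{\rho_2}\omega_y(s)\frac{ds}s.\tag{6.6}$$

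**Step 2.** *Iteration over scales.* Put $\rho_0=R/2$, $\rho_{k+1}=\rho_k^{19/20}$ and $b_0=b$. We construct nested discs $D_k=B_{\rho_k}(b_k)$ with
$$\|\mathcal J(u)-2\pi d\delta_{b_k}\|_{D_k}\le\rho_k^{9/10},\qquad\int_{D_k}e(u)\le2\pi\log\rho_k+K_k,\qquad K_k\le K_0+1.$$
By (6.2), this holds for $k=0$ with a universal $K_0$. We continue as long as $\rho_k\ge\rho_*$, where $\rho_*$ is a large constant.

Proposition 6.1 in $D_k$ gives a degree and a point $b_{k+1}$. Testing both Jacobian estimates with $\rho_k-|x-b_k|$ shows that the degree is $d$ and that $|b_{k+1}-b_k|\le\rho_k^{9/10}$. The new error is at most $\rho_k^{5/6}\le\rho_{k+1}^{9/10}$.

Now apply (6.6) about $b_{k+1}$, between the radii $\rho_{k+1}$ and $\rho_k-\rho_k^{9/10}$. It shows that we can take $K_{k+1}=K_k+C\rho_k^{-1/10}$. These increments add up to at most $1$ if $\rho_*$ is large.

Let $a$ be the last centre. Then $|a-b_k|\le2\rho_k^{9/10}$ for all $k$, so $a=o(R)$. We claim that

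$$\|\mathcal J(u)-2\pi d\delta_a\|_{B_\rho(a)}\le C\rho^{18/19}\qquad\text{for }\rho_*\le\rho\le R-|a|.\tag{6.7}$$

If $\rho_{k+1}\le2\rho\le\rho_k$, this follows from the estimate in $D_k\supset B_\rho(a)$. If $\rho\ge R/4$, it follows from the estimate in $B_R$. A fixed shift of $a$ only changes the constants.

**Step 3.** *Conclusion.* Dyadic summation of (6.7) gives $\int_\rho^{R-|a|}\omega_a(s)\,ds/s\le C\rho^{-1/19}$. We use (6.6) on $B_{R-|a|}(a)\setminus B_\rho(a)$, and note that $\int|\nabla\theta_a|^2=o(1)$ on $B_R\setminus B_{R-|a|}(a)$. This gives (6.5) with $e^{-id\theta_a}$ in place of $e^{-i\theta_a}$.

By (6.2), the integral on its right side is bounded. Lemma 6.2 and lower semicontinuity then show that $e^{i(1-d)\theta}$ has finite Dirichlet energy in $B_1$. Hence $d=1$. $\square$

**Lemma 6.4.** *After applying $m\mapsto-m$ and the reflection $m\mapsto(m',-m_3)(x',-x_3)$ if necessary, (5.1) holds.*

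**Proof.** The first transformation fixes the sign in Lemma 6.2, and the second does not change $u$. We use $a$ as the origin.

**Step 1.** *Compactness.* By (6.2) and (6.5), $\mathcal N(m)$ is bounded, and so is the exchange energy in $\{r<\rho\}$ for every fixed $\rho$. So $\|m^\sharp\|\to0$, and $\bar m\rightharpoonup n$ in $H^1_{loc}(\mathbb R^2)$. The limit has values in $\mathbb S^2$ and satisfies (3.1).

**Step 2.** *The limit is a planar vortex.* Let $m^+=(m',|m_3|)$ and $n^+=(n',|n_3|)$. Let $O:\mathbb R^2\to SO(3)$ be smooth and equal to $I$ outside some $B_\rho$.

The difference $\overline{Om^+}{}'-u$ is bounded in $H^1$. By (2.4), $S(\overline{Om^+}{}')=S(u)+o(1)$. In the difference $|\nabla(Om^+)|^2-|\nabla m^+|^2$, the terms quadratic in $\nabla m^+$ cancel, so we can pass to the weak limit. By minimality and (2.7),
$$0\le E(Om^+)-E(m)\to\mathcal E(On^+;B_\rho)-\mathcal E(n^+;B_\rho).$$

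Thus $n^+$ is a weak solution of (1.2). In two dimensions, weak $H^1$ solutions of the harmonic map equation with a bounded source term are Hölder continuous [10, 25]. The usual bootstrap then shows that $n^+$ is smooth. By Proposition 3.1, it is a translate of some $\mathcal R_\beta M$.

In particular $|n_3|$ is locally bounded below, so $n_3\in H^1_{loc}$ has a constant sign. After a reflection and a fixed shift of $a$, we have $n=\mathcal R_\beta M$.

**Step 3.** *No energy is lost.* For fixed large $\rho$, set
$$\mathcal D_\rho=S(u)+\|\nabla(m-n)\|^2_{L^2(r<\rho)}+\|m_3\|^2_{H^1(r>\rho)}+\|\nabla m'^\sharp\|^2_{L^2(r>\rho)}+\tfrac12\|\nabla(e^{-i\theta}u)\|^2_{L^2(r>\rho)}.$$
By (2.7), (6.5) and the weak convergence,
$$E(m)\ge\mathcal E(M;B_\rho)+2\pi\log\frac R\rho+\mathcal D_\rho-C\rho^{-1/19}-o(1).$$
Comparison with (2.9) and (1.4) gives $\limsup\mathcal D_\rho\le C\rho^{-1/19}$. We also have $m\to n$ locally in $L^2$. Letting $\rho\to\infty$ proves (5.1). $\square$

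**Proof of Theorem 1.2.** The four maps (1.6) form the orbit of $m^*$ under the two transformations of Lemma 6.4. In particular they have the same energy. Suppose that i) fails for every choice of $t_0$ and $K$. Then there is a sequence satisfying (6.1) with minimisers outside this orbit. This contradicts Lemma 6.4 and Proposition 5.1.

For ii), replacing $m_\theta^*$ by $|m^*_\theta|$ does not change the energy. So $m^*_\theta\ge0$ by i). Away from the axis,
$$-\Delta m^*_\theta+r^{-2}m^*_\theta=\Lambda^*m_\theta^*,\qquad\Lambda^*\in L^2(\Omega),$$
and Harnack's inequality gives $m_\theta^*>0$. Finally, for $v=M-m^*$, the equation for $m^*$ gives $E(M)-E(m^*)=Q^*(v)+S(v)=O(t^{1/2})$. The expansion follows from (2.9) and (1.4). $\square$

## 7 Configurations without an interior vortex. Proof of Theorem 1.3

The competitor follows the pattern studied by Ignat-Knüpfer [11]. A $360^\circ$ Néel wall runs along a radius and carries the winding of $e_\theta$ to the boundary.

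**Proof of Theorem 1.3.** **Step 1.** *Construction.* We work in $B_1$, with $|\theta|\le\pi$. Let
$$\delta=(\log R)^{-1/4},\qquad\rho=(\log R)^{-3},\qquad L=\log(1+1/\delta)\ge\tfrac14\log\log R,$$
and define
$$\ell(s)=\min\Big(1,\frac{\log(1+s/\delta)}L\Big),\qquad\alpha=\frac\theta{1-r},\qquad\Xi=\pi+\pi\operatorname{sgn}(\alpha)\,\ell(|\alpha|).$$
The phase $\psi=\theta+\frac\pi2-\Xi$ is bounded and takes the same value at $\theta=\pm\pi$. It satisfies $|\nabla\psi|\le C/(\delta\,\mathsf d)$, where $\mathsf d$ is the distance to the two points $(0,0)$ and $(1,0)$. Set
$$u_1=e^{i\psi}=\cos\Xi\,e_\theta+\sin\Xi\,e_r,\qquad u_2=e^{i\psi\min(1,\mathsf d/\rho)},\qquad m(x)=(u_2(x'/R),0).$$
Then
$$\|\nabla m\|^2\le C\delta^{-2}|\log\rho|\le C\sqrt{\log R}\,\log\log R.$$

The field $(u_2-u_1)\mathbf 1_{B_1}$ is bounded, is supported in two discs of radius $\rho$, and has total variation at most $C\rho/\delta$. By (2.2) and (2.3),

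$$S(m)\le CtR\,\|\operatorname{div}(u_1\mathbf 1_{B_1})\|^2_{\dot H^{-1/2}}+CtR\,\frac\rho\delta\log\frac Rt.\tag{7.1}$$

Our assumption implies $tR\log(R/t)\le C(\log R)^2\log\log R$. So the last term is bounded.

**Step 2.** *The charge of the wall.* Since $\sin\Xi=0$ on $\partial B_1$,
$$\operatorname{div}(u_1\mathbf 1_{B_1})=\operatorname{div}G+\frac1r\partial_r(r\sin\Xi),\qquad G=-\big(1+\cos(\pi\ell(|\alpha|))\big)e_\theta.$$
Both terms are supported in $\{|\alpha|\le1\}$. There we have
$$|\sin\Xi|\le\frac\pi L\log\frac1{|\alpha|},\qquad|\partial_r\Xi|\le\frac\pi{L(1-r)},\qquad dx'=r(1-r)\,dr\,d\alpha.$$
So the second term has norm at most $C/L$ in $L^{4/3}(\mathbb R^2)\subset\dot H^{-1/2}(\mathbb R^2)$.

For the first term, extend $G$ to the half-space $\{(x',y):y>0\}$. For $r<1$ we replace $|\alpha|$ by
$$s=\frac{\sqrt{r^2\theta^2+y^2}}{r(1-r)},$$
and for $r\ge1$ we extend by zero. Where $s\le1$, we have $|\nabla s|\le C/(r(1-r))$, and the volume element is $\pi r^2(1-r)^2s\,ds\,dr$. By the trace inequality,
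$$\|\operatorname{div}G\|^2_{\dot H^{-1/2}}\le\|G\|^2_{\dot H^{1/2}}\le C\int_0^1\big(\ell'(s)^2+(1-\ell(s))^2\big)s\,ds\le\frac CL.$$

**Step 3.** *Conclusion.* If $K$ is large, Steps 1 and 2 give
$$\min E\le C\sqrt{\log R}\,\log\log R+\frac{CtR}{\log\log R}\le\log R.$$
For a minimiser, (2.8) shows that Proposition 6.1 applies with $d=0$. This is the asserted bound on the Jacobian.

Finally, an axially symmetric magnetisation satisfies $|\nabla'm'|^2\ge(1-m_3^2)/r^2$. By (2.8), its energy is at least
$$\|\nabla'm'\|^2+\tfrac12\|m_3\|^2\ge2\pi\log\frac R2>\log R.$$
So it is not a minimiser. $\square$

## References

[1] W. F. Brown, Jr. The fundamental theorem of fine-ferromagnetic-particle theory. *J. Appl. Phys.*, 39:993–994, 1968.

[2] R. Cantero-Álvarez. *Pattern, Walls and Vortex: A micromagnetic excursion*. PhD thesis, Universität Bonn, 2009.

[3] H.-G. Chen, Y. Liu, J. Wei, and W. Yang. On Brezis' open problem 2.2. arXiv:2608.15957, 2026.

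[4] R. P. Cowburn, D. K. Koltsov, A. O. Adeyeye, M. E. Welland, and D. M. Tricker. Single-domain circular nanomagnets. *Phys. Rev. Lett.*, 83:1042, 1999.

[5] A. DeSimone, H. Knüpfer, and F. Otto. 2-d stability of the Néel wall. *Calc. Var. Partial Differential Equations*, 27:233–253, 2006.

[6] G. Di Fratta, C. B. Muratov, T. M. Simon, and V. V. Slastikov. Uniqueness and radial symmetry of magnetic skyrmions. arXiv:2611.02141, 2026.

[7] H. F. Ding, A. K. Schmid, D. Li, K. Yu. Guslienko, and S. D. Bader. Magnetic bistability of Co nanodots. *Phys. Rev. Lett.*, 94:157202, 2005.

[8] P. Grisvard. *Elliptic problems in nonsmooth domains*. Pitman, 1985.

[9] F. B. Hang and F. H. Lin. Static theory for planar ferromagnets and antiferromagnets. *Acta Math. Sin. (Engl. Ser.)*, 17:541–580, 2001.

[10] F. Hélein. *Harmonic maps, conservation laws and moving frames*. Cambridge University Press, second edition, 2002.

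[11] R. Ignat and H. Knüpfer. Vortex energy and 360° Néel walls in thin-film micromagnetics. *Comm. Pure Appl. Math.*, 63:1677–1724, 2010.

[12] R. Ignat and M. Kurzke. Global Jacobian and Γ-convergence in a two-dimensional Ginzburg-Landau model for boundary vortices. *J. Funct. Anal.*, 280:108928, 2021.

[13] R. Ignat and M. Kurzke. An effective model for boundary vortices in thin-film micromagnetics. *Math. Models Methods Appl. Sci.*, 33, 2023. arXiv:2202.02778.

[14] R. Ignat and L. Nguyen. Local minimality of $\mathbb R^N$-valued and $\mathbb S^N$-valued Ginzburg-Landau vortex solutions in the unit ball $B^N$. *Ann. Inst. H. Poincaré Anal. Non Linéaire*, 41:663–724, 2024.

[15] R. Ignat and L. Nguyen. Global minimality of the degree-one Ginzburg-Landau vortex solution in the unit ball in dimensions $n\ge2$. arXiv:2609.35398, 2026.

[16] R. Ignat and F. Otto. A compactness result in thin-film micromagnetics and the optimality of the Néel wall. *J. Eur. Math. Soc.*, 10:909–956, 2008.

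[17] R. Ignat and F. Otto. A compactness result for Landau state in thin-film micromagnetics. *Ann. Inst. H. Poincaré Anal. Non Linéaire*, 28:247–282, 2011.

[18] P.-E. Jabin, F. Otto, and B. Perthame. Line-energy Ginzburg-Landau models: zero-energy states. *Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)*, 1:187–202, 2002.

[19] R. L. Jerrard and D. Spirn. Refined Jacobian estimates for Ginzburg-Landau functionals. *Indiana Univ. Math. J.*, 56:135–186, 2007.

[20] R. V. Kohn and V. V. Slastikov. Another thin-film limit of micromagnetics. *Arch. Ration. Mech. Anal.*, 178:227–245, 2005.

[21] M. Kurzke. Boundary vortices in thin magnetic films. *Calc. Var. Partial Differential Equations*, 26:1–28, 2006.

[22] P. Mironescu. On the stability of radial solutions of the Ginzburg-Landau equation. *J. Funct. Anal.*, 130:334–344, 1995.

[23] P. Mironescu. Les minimiseurs locaux pour l'équation de Ginzburg-Landau sont à symétrie radiale. *C. R. Acad. Sci. Paris Sér. I Math.*, 323:593–598, 1996.

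[24] R. Moser. Boundary vortices for thin ferromagnetic films. *Arch. Ration. Mech. Anal.*, 174:267–300, 2004.

[25] R. Moser. *Partial regularity for harmonic maps and related problems*. World Scientific, 2005.

[26] F. Pacard and T. Rivière. *Linear and nonlinear aspects of vortices: The Ginzburg-Landau model*. Birkhäuser, 2000.

[27] E. Sandier and S. Serfaty. *Vortices in the magnetic Ginzburg-Landau model*. Birkhäuser, 2007.

[28] T. Shinjo, T. Okuno, R. Hassdorf, K. Shigeto, and T. Ono. Magnetic vortex core observation in circular dots of permalloy. *Science*, 289:930–932, 2000.
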